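\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ji}{\langle}
\newcommand{\jd}{\rangle}
\newcommand{\tres}{|\!|\!|}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Hall-MHD without resistivity]{On a class of finite energy solutions to the Hall-MHD equations without resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the incompressible Hall-MHD equations without resistivity, viscous or inviscid, are locally well-posed for an open class of smooth finite energy data in $\R^3$. No smallness and no symmetry are required. The initial magnetic field tends to zero at infinity at a prescribed polynomial rate and has no bounded field line. We also justify the limit of vanishing resistivity, and we obtain the same results for electron MHD. As in work of Linares, Ponce and Santos on derivative Schr\"odinger equations, a weighted lower bound on the datum is used to build, from the datum itself, a linear structure which absorbs the terms that lose a derivative.
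\end{abstract}

\maketitle

\section{Introduction}

This paper is about the initial value problem (IVP) for the incompressible Hall magnetohydrodynamic (Hall-MHD) equations
\begin{equation}\label{hall}
\begin{cases}
\p_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p=\nu\Delta u,\qquad x\in\R^3,\ t\ge0,\\
\p_tB+u\cdot\nabla B-B\cdot\nabla u+\curl(\curl B\times B)=\e\Delta B,\\
\dv u=\dv B=0,\qquad (u,B)(0)=(u_0,B_0).
\end{cases}
\end{equation}
Here $u$ is the velocity, $B$ is the magnetic field, $p$ is the total pressure and $\nu\ge0$ is a fixed viscosity. Our subject is the case of zero resistivity, $\e=0$. The system models plasmas at scales where ions and electrons move differently (see \cite{Li}, \cite{ADFL}). Smooth decaying solutions with $\e=\nu=0$ conserve the energy $\int |u|^2+|B|^2\,dx$.

For $\e>0$, Chae, Degond and Liu \cite{CDL} proved local well-posedness in Sobolev spaces. Chae, Wan and Wu \cite{CWW} showed that the weaker dissipation $(-\Delta)^\gamma B$, $\gamma>1/2$, is enough. Recent work on electron MHD with other regularizing terms includes \cite{Peng} and \cite{HPY}.

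For $\e=0$ the system is quasilinear and dispersive. Its principal part has the symbols $\pm|\xi|\,(B\cdot\xi)$, so it degenerates where $B$ vanishes. Chae and Weng \cite{CW} ruled out global well-posedness in Sobolev spaces. Jeong and Oh proved ill-posedness near degenerate stationary fields, including the zero field \cite{JO1}, and then for compactly supported data in $\R^3$ \cite{JO2}; see also \cite{Zhu}. On the positive side, local solutions exist for axisymmetric data with a purely azimuthal magnetic field \cite{JKL}, in which case the Hall term is of first order.

The closest result to ours is again due to Jeong and Oh \cite{JO3}. They proved local well-posedness of electron MHD for large perturbations of a nonzero \emph{uniform} field, assuming that the field does not vanish and that its bicharacteristics are not trapped. Such fields have infinite energy. A field of finite energy must degenerate at infinity. To our knowledge it has been open whether \eqref{hall} with $\e=0$, or electron MHD, is well-posed for any open class of finite energy data. We shall exhibit such a class.

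Our weighted lower bound on the datum comes from Schr\"odinger equations with rough nonlinearities. Cazenave and Naumkin \cite{CN} observed that the lower bound
\begin{equation}\label{CN}
\inf_x\,\ji x\jd^m|u_0(x)|>0
\end{equation}
persists for a short time, so that a decaying solution can be kept away from the value at which the equation is singular. Linares, Ponce and Santos \cite{LPS} used \eqref{CN} for the equation $\p_tu=i\p_x^2u+\mu|u|^\alpha\p_xu$, $0<\alpha<1$. Its first order term loses a derivative and does not become small with the time interval. They reached data of arbitrary size by placing the coefficient $\mu|u_0|^\alpha$, computed from the datum, in the linear part of the equation. This coefficient is smooth thanks to \eqref{CN}, and it satisfies the integrability conditions of the linear theory in \cite{Miz} and \cite{KPV}.

To state our result we fix $3/2<m<2$ and set $\om(x)=\ji x\jd^{m/2}$. Define
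\[
\|f\|_{H^k_\om}^2=\sum_{|\alpha|\le k}\|\om^{|\alpha|}\p^\alpha f\|_{L^2}^2,\qquad
N(f)=\sum_{|\alpha|\le3}\|\ji x\jd^2\om^{|\alpha|}\p^\alpha f\|_{L^\infty},
\]
and $H^\infty_\om=\bigcap_kH^k_\om$. The role of the uniform field is taken by
\begin{equation}\label{model}
B_*=\nabla\frac{x_1}{\om}\times\nabla\frac{x_2}{\om}
=\frac1{\ji x\jd^m}\Big(e_3+\frac{m}{2\ji x\jd^2}\,(x_1x_3,\;x_2x_3,\;-x_1^2-x_2^2)\Big).
\end{equation}
This field is divergence free, belongs to $H^\infty_\om$, and satisfies
\begin{equation}\label{model2}
B_{*,3}\ge(1-m/2)\ji x\jd^{-m},\qquad |\p^\alpha B_*|\le C_\alpha\ji x\jd^{-m-|\alpha|}.
\end{equation}
For $\kappa\ne0$, let $\mathcal X$ be the set of pairs $U=(u,B)$ of divergence free fields in $H^\infty_\om$ with
\begin{equation}\label{h1}
N(B-\kappa B_*)<\infty .
\end{equation}
Its topology is given by the distances $\|U-U'\|_{H^k_\om}$, $k\ge0$, and $N(B-B')$. A field line of $B$ is a maximal integral curve of $B$.

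\begin{theorem}\label{main}
Let $\nu\ge0$, $3/2<m<2$ and $\kappa\neq0$. Suppose that $(u_0,B_0)\in\mathcal X$, that
\begin{equation}\label{h2}
\inf_x\,\ji x\jd^m|B_0(x)|\ge\lambda>0,
\end{equation}
and that
\begin{equation}\label{h3}
\text{no field line of $B_0$ is contained in a bounded set.}
\end{equation}
Then there is $T>0$ such that the IVP \eqref{hall} with $\e=0$ has a solution
\begin{equation}\label{class}
U=(u,B)\in C^\infty([0,T]:H^\infty_\om)\cap C([0,T]:\mathcal X),
\end{equation}
which is unique in $C([0,T]:H^3(\R^3))$. For each $t\in[0,T]$ the field $B(t)$ satisfies \eqref{h3}, and \eqref{h2} with $\lambda/2$ in place of $\lambda$. Moreover:

{\rm(i)} The data satisfying \eqref{h2} for some $\lambda$ and \eqref{h3} form an open subset of $\mathcal X$. Each of them has a neighborhood on which $T$ can be chosen constant and the data-to-solution map is continuous into $C([0,T]:\mathcal X)$.

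{\rm(ii)} For $0<\e\le1$ the solution $U^\e$ of \eqref{hall} with the same datum exists on $[0,T]$. As $\e\to0$ it converges to $U$ in $C([0,T]:H^k_\om)$ for every $k$, and
\[
\sup_{[0,T]}\|U^\e-U\|_{L^2}\le C\e .
\]
\end{theorem}

\begin{remark}
(a) There is no restriction on the size of $u_0$, $\kappa$ or $B_0-\kappa B_*$. Condition \eqref{h3} holds whenever $B_{0,3}>0$. Thus $B_0=\kappa B_*+(\p_2f,-\p_1f,0)$ is allowed for every Schwartz function $f$ and every $\kappa>0$. So is $\kappa B_*+b$ for any divergence free $b\in C_c^\infty$, once $\kappa$ is large. In general the field lines may turn back and be knotted, and nothing is assumed about bicharacteristics.

(b) A zero of $B_0$ is a bounded field line, so \eqref{h1} and \eqref{h3} imply \eqref{h2} for some $\lambda$. We display \eqref{h2} because the proof uses it directly.

(c) The range of $m$ is the natural one. A field of size $\ji x\jd^{-m}$ has finite energy exactly when $m>3/2$. For $m\ge2$ no divergence free field satisfies $\lambda\ji x\jd^{-m}\le B_3\le|B|\le C\ji x\jd^{-m}$. To see this, compare the flux through a large horizontal disc with the flux through a hemisphere with the same boundary.

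(d) The formula \eqref{model} is used only in Lemma \ref{frame}. Proposition \ref{exist} gives a solution for every datum in $H^\infty_\om$ for which the conclusion of that lemma holds.

(e) The theorem is set in the smooth category. We bound the $H^s_\om$-norm of the solution in terms of the $H^{2s+4}_\om$-norm of the datum, and we do not claim well-posedness in a single Sobolev space. By \cite{JO2}, some non-degeneracy hypothesis is unavoidable.
\end{remark}

Let us describe the argument. If the equation for $B$ is differentiated $s$ times, one finds terms
\begin{equation}\label{bad}
(\p B\cdot\nabla)\curl\p^{s-1}B .
\end{equation}
They are of order $s+1$ and, as in \cite{LPS}, their coefficients are large however short the time interval is. We likewise absorb them in a linear structure computed from the datum. It consists of three vector fields $X_j$ that solve
\begin{equation}\label{gauge}
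X_j\cdot\nabla B_0-B_0\cdot\nabla X_j=c_jB_0
\end{equation}
with bounded functions $c_j$. The lower bound \eqref{h2} lets us divide by $B_0$ and integrate along its field lines, and the convergence of the resulting integrals is the analogue of Mizohata's condition \cite{Miz}. The solutions have size $\om$, which explains the spaces $H^k_\om$. When the tensor $\p^sB$ is contracted with such fields, the terms \eqref{bad} cancel.

Here the resemblance to \cite{LPS} ends. The principal coefficient in \eqref{hall} depends on the solution and vanishes at infinity, and we use no local smoothing estimate. The cancellation leaves a remainder of order $s+1$, but one of its derivatives is $B\cdot\nabla$. The equation trades $(B\cdot\nabla)\nabla$ for $\p_t$, so the estimates close if $\p_t$ and $\om\nabla$ are counted as having the same order.

Some ingredients are classical. The field $B$ is frozen into the electron velocity $u-\curl B$, and we transport the $X_j$ by the same flow, in the manner of Chemin's striated regularity \cite{Ch}. The $L^2$ estimate without loss for the linearized system appears in \cite{JO1}.

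The argument also applies to the model treated in \cite{JO3}.

\begin{theorem}\label{thm2}
The statement of Theorem \ref{main}, with $u$ omitted, holds for the electron MHD equation
\[
\p_tB+\curl(\curl B\times B)=\e\Delta B,\qquad \dv B=0,\qquad B(0)=B_0 .
\]
\end{theorem}

Section 2 contains the construction of the fields $X_j$ and the linear estimates. The two theorems are proved in Section 3.

\subsection{Notation}
We write $\ji x\jd=(1+|x|^2)^{1/2}$, $\|\cdot\|=\|\cdot\|_{L^2(\R^3)}$ and $[X,B]=X\cdot\nabla B-B\cdot\nabla X$. Repeated indices are summed, and $a\lesssim b$ means $a\le Cb$.

Put $\p_0=\p_t$. For a string $\mu=(\mu_1,\dots,\mu_k)\in\{0,1,2,3\}^k$ we set $|\mu|=k$, $\p_\mu=\p_{\mu_1}\cdots\p_{\mu_k}$ and $w_\mu=\om^l$, where $l$ is the number of nonzero entries of $\mu$. For $f=f(t,x)$ let
\[
|f|_k^2=\sum_{|\mu|\le k}w_\mu^2|\p_\mu f|^2,\qquad
\tres f\tres_k=\big\|\,|f|_k\big\|,\qquad
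G_k(f)^2=\sum_{|\mu|=k}w_\mu^2|\nabla\p_\mu f|^2 .
\]
The norm $\tres f\tres_k$ is taken at a fixed time, but it contains time derivatives.

With $v=u-\curl B$, the second equation of \eqref{hall} can be written in either of the forms
\begin{equation}\label{frozen}
\p_tB+[v,B]=\e\Delta B,\qquad
\p_tB+v\cdot\nabla B-B\cdot\nabla u+B\cdot\nabla\curl B=\e\Delta B .
\end{equation}

\section{Linear Estimates}

Except in Lemma \ref{frame}, $\om$ may be any of the weights
\begin{equation}\label{weights}
\ji x\jd^\theta\qquad\text{or}\qquad \om_n=\big(\ji x\jd/\ji x/n\jd\big)^\theta,\qquad 0\le\theta\le1,\quad n\ge1 .
\end{equation}
They all satisfy
\[
1\le\om\le\ji x\jd,\qquad|\nabla\om|\le1,\qquad|\nabla^2\om|\le C/\om ,
\]
and the constants below do not depend on $n$. Each $\om_n$ is bounded, and $\om_n\uparrow\ji x\jd^\theta$.

\begin{lemma}\label{basic}
For functions in $H^\infty_\om$ and integers $k\ge0$ one has
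\begin{align}
\om^{3/2+|\alpha|}|\p^\alpha f|&\lesssim\|f\|_{H^{|\alpha|+2}_\om},\label{sob}\\
\|(-\Delta)^{-1}\p_i\p_jF_{ij}\|_{H^k_\om}&\lesssim\|F\|_{H^k_\om},\label{press}\\
\|\om^k\nabla F\|&\lesssim\|\om^k\curl F\|+\|\om^k\dv F\|+\|\om^kF\|,\label{divcurl}\\
\|f\|_{H^k_\om}^2&\lesssim\|f\|\,\|f\|_{H^{2k}_\om}.\label{interp}
\end{align}
The space $H^k_\om$ is an algebra for $k\ge3$. If $s\ge8$, $k_1,k_2\le s$ and $k_1+k_2\le s+2$, then
\begin{equation}\label{prod}
\big\|\,|f|_{k_1}|f|_{k_2}\big\|\lesssim\tres f\tres_{s-1}\tres f\tres_s .
\end{equation}
\end{lemma}

\begin{proof}
On the ball with center $x$ and radius $\om(x)/2$ the weight is comparable to $\om(x)$. The rescaled embedding $H^2\subset L^\infty$ on this ball gives \eqref{sob}. The algebra property and \eqref{prod} follow by estimating the factor of lower order in $L^\infty$; note that $\min(k_1,k_2)+2\le s-1$.

For $k=0$, \eqref{press} is Plancherel's theorem. Let $k\ge1$ and $|\beta|=k-1$. The function $q=\p^\beta(-\Delta)^{-1}\p_i\p_jF_{ij}$ solves $-\Delta q=\dv h$ with $\|\om^kh\|\lesssim\|F\|_{H^k_\om}$. Multiplying by $\om_n^{2k}q$ and integrating by parts, we get
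\[
\|\om_n^k\nabla q\|\lesssim\|\om_n^kh\|+\|\om_n^{k-1}q\| .
\]
Induction on $k$ and monotone convergence give \eqref{press}.

For \eqref{divcurl}, apply the identity $\|\nabla h\|^2=\|\curl h\|^2+\|\dv h\|^2$ to $h=\om^kF$. Finally, one integration by parts gives $\|f\|_{H^k_\om}^2\lesssim\|f\|_{H^{k-1}_\om}\|f\|_{H^{k+1}_\om}$, and \eqref{interp} follows by iteration.
\end{proof}

We call a triple of smooth vector fields $X_1,X_2,X_3$ on $\R^3$ a \emph{$K$-frame} if
\begin{equation}\label{Kframe}
\om^{-1}|X_j|+|\nabla X_j|+\om|\nabla^2X_j|\le K,\qquad|\det(X_1,X_2,X_3)|\ge\om^3/K .
\end{equation}
It is \emph{adapted} to $B_0$ if $[X_j,B_0]=c_jB_0$ for smooth functions $c_j$ with $|c_j|\le K$.

\begin{lemma}\label{frame}
Let $\om=\ji x\jd^{m/2}$ and let $B_0$ be as in Theorem \ref{main}. There are $K,\delta>0$ such that every smooth field $B_0'$ with $N(B_0'-B_0)\le\delta$ satisfies \eqref{h3}, satisfies \eqref{h2} with $\lambda/2$, and has an adapted $K$-frame.
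\end{lemma}

\begin{proof}
Replacing $B_0$ by $-B_0$ if necessary, we may assume $\kappa>0$. Let $\mathcal C^k$ be the class of functions $f$ such that $\om^{|\alpha|}\p^\alpha f$ is bounded for $|\alpha|\le k$. The main task is to find a smooth map $\varphi:\R^3\to\R^2$ with
\begin{equation}\label{labels}
B_0\cdot\nabla\varphi=0,\qquad\om\nabla\varphi\in\mathcal C^2,\qquad|\nabla\varphi_1\times\nabla\varphi_2|\gtrsim\om^{-2}.
\end{equation}

\emph{Step 1: coordinates.} Let $y=(x_1,x_2)/\om$ and $z=x_3$. For fixed $z$, $|y|$ is an increasing and unbounded function of $|(x_1,x_2)|$, because $m<2$. The Jacobian of $x\mapsto(y,z)$ is $B_{*,3}>0$. Hence this map is a diffeomorphism of $\R^3$.

The matrix with rows $\om\nabla y_1$, $\om\nabla y_2$, $e_3$ has entries in every $\mathcal C^k$, and its determinant is at least $1-m/2$. Therefore the vector fields
\[
S_1=\p_{y_1},\qquad S_2=\p_{y_2},\qquad S_3=\om\,\p_z
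\]
and the fields $\om\p_{x_i}$ are combinations of each other with coefficients in every $\mathcal C^k$. In particular, either family can be used to test membership in $\mathcal C^k$. The commutators $[S_a,S_b]$ are also such combinations of the $S_a$.

\emph{Step 2: the exterior region.} Put $b_0=B_0-\kappa B_*$. Since $m<2$, there is $R$ such that
\[
\ji x\jd^m|b_0|\le\kappa(1-m/2)/4\qquad\text{for }|x|\ge R .
\]
Take a smooth $0\le\chi\le1$ equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge2R$. Set $\tilde B=\kappa B_*+\chi b_0$. Then $\tilde B_3\gtrsim\om^{-2}$ everywhere. As $B_*\cdot\nabla y=0$, the field lines of $\tilde B$ are the graphs of the solutions of
\begin{equation}\label{ode}
\frac{dy}{dz}=g(y,z),\qquad g=\frac{\chi\,b_0\cdot\nabla y}{\tilde B_3}.
\end{equation}
By \eqref{h1}, $\ji x\jd^2\om^{-1}g\in\mathcal C^3$. Since $\om^2\le\ji x\jd^2$, it follows that
\[
\om g\in\mathcal C^3,\qquad|\p_y^\gamma g|\lesssim\ji z\jd^{m/2-2}\quad(|\gamma|\le3).
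\]
The last bound is integrable in $z$. By Gronwall's inequality, the flow of \eqref{ode} between any two heights is a diffeomorphism of $\R^2$ at bounded distance from the identity, and its derivatives of orders $1,2,3$ are bounded independently of the heights.

Let $\tilde\varphi(y,z)$ be the value at height $0$ of the solution through $(y,z)$. Then $x\mapsto(\tilde\varphi,z)$ is a diffeomorphism of $\R^3$, the derivatives $\p_y^\gamma\tilde\varphi$ are bounded for $1\le|\gamma|\le3$, and $\det\p_y\tilde\varphi\gtrsim1$. Furthermore,
\[
S_3\tilde\varphi=-\om g\cdot\nabla_y\tilde\varphi .
\]
This identity and the commutation relations show, by induction on the order and on the number of factors $S_3$, that all $S$-derivatives of $\tilde\varphi$ of orders $1,2,3$ are bounded. The third component of $\nabla\tilde\varphi_1\times\nabla\tilde\varphi_2$ is $B_{*,3}\det\p_y\tilde\varphi$. Thus $\tilde\varphi$ satisfies \eqref{labels} with $\tilde B$ in place of $B_0$.

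\emph{Step 3: the interior region.} Choose $L$ so that $|\tilde\varphi|<L$ on the ball $|x|\le2R$. Outside this ball $B_0=\tilde B$. Consider the compact cylinder
\[
Q=\{|x_3|\le3R,\ |\tilde\varphi|\le L\}.
\]
Its lateral boundary consists of arcs of field lines of $B_0$, and $B_{0,3}>0$ for $|x_3|\ge3R$. No half of a field line can remain in $Q$, since its limit set would contain a bounded field line, contrary to \eqref{h3}. So every line that meets $Q$ enters through the bottom and leaves through the top. The other lines are lines of $\tilde B$. Hence every field line of $B_0$ crosses the plane $x_3=-3R$ exactly once, and it does so transversally.

Define $\varphi(x)$ as the value of $\tilde\varphi$ at the point where the line through $x$ crosses that plane. Then $\varphi$ is a smooth submersion and $B_0\cdot\nabla\varphi=0$. We have $\varphi=\tilde\varphi$ where $x_3\le-3R$ or $|\tilde\varphi|\ge L$. For $x_3\ge3R$ we have $\varphi=h\circ\tilde\varphi$, where $h$ is a diffeomorphism of $\R^2$ equal to the identity outside a disc. Only the compact set $Q$ remains, so \eqref{labels} holds.

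\emph{Step 4: the frame.} Let $e$ be the unit vector in the direction of $\nabla\varphi_1\times\nabla\varphi_2$, and let $X_1,X_2,X_3$ be the basis dual to $\nabla\varphi_1,\nabla\varphi_2,e/\om$. By \eqref{labels}, $X_j/\om\in\mathcal C^2$ and $|\det(X_1,X_2,X_3)|\gtrsim\om^3$. This is \eqref{Kframe}.

The functions $X_j\cdot\nabla\varphi$ and $B_0\cdot\nabla\varphi$ are constant, so $[X_j,B_0]\cdot\nabla\varphi=0$. Therefore $[X_j,B_0]=c_jB_0$ with $c_j$ smooth. By \eqref{model2}, \eqref{h1} and the lower bound \eqref{h2},
\[
|c_j|\lesssim\frac{\om|\nabla B_0|+|B_0|}{|B_0|}\lesssim\frac1\lambda .
\]

\emph{Step 5: nearby fields.} Let $N(B_0'-B_0)\le\delta$ with $\delta$ small. Then \eqref{h2} holds with $\lambda/2$, and Step 2 applies with the same $R$ and uniform constants. So $L$ can be fixed, and the cylinders $Q$ stay in a fixed compact set $Q_1$.

By compactness there is $\ell$ such that the lines of $B_0$ through $Q_1$ reach $x_3>3R+1$ forwards, and $x_3<-3R-1$ backwards, within arc length $\ell$. For small $\delta$, the lines of $B_0'$ through $Q_1$ then cross the slab $|x_3|\le3R$ within arc length $2\ell$. This gives \eqref{h3} for $B_0'$. The bounds in Step 3 depend only on $\ell$, on the constants of Step 2, on the local $C^3$-norm of the field and on its lower bound. Hence $K$ is uniform.
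\end{proof}

We next transport the frame. Resistivity destroys the relation \eqref{gauge}, but only by an amount $O(\e)$.

\begin{lemma}\label{transport}
Let $v,B$ be smooth on $[0,T]\times\R^3$, with $\dv v=0$, $\p_tB+[v,B]=\e\Delta B$, and
\[
\sum_{k\le3}\om^k\big(|\nabla^kv|+|\nabla^kB|\big)\le M .
\]
Starting from a $K$-frame adapted to $B(0)$, solve
\[
\p_tX_j+[v,X_j]=0,\qquad\p_tc_j+v\cdot\nabla c_j=0 .
\]
Put $K_t=CKe^{CMt}$, where $C$ is a large absolute constant. Then the $X_j(t)$ form a $K_t$-frame, $|c_j|\le K$, and
\[
|\p_tX_j|\le MK_t,\qquad\big|[X_j,B]-c_jB\big|\le\e tMK_t .
\]
\end{lemma}

\begin{proof}
Let $D_t=\p_t+v\cdot\nabla$ and $X=X_j$. Differentiating $D_tX=X\cdot\nabla v$ gives
\begin{align*}
|D_t\nabla X|&\lesssim|\nabla v||\nabla X|+|\nabla^2v||X|,\\
|D_t\nabla^2X|&\lesssim|\nabla v||\nabla^2X|+|\nabla^2v||\nabla X|+|\nabla^3v||X| .
\end{align*}
Also $|D_t\om|\le M\om$. So the triple $(X/\om,\nabla X,\om\nabla^2X)$ grows at most like $e^{CMt}$ along the trajectories of $v$. The functions $c_j$ and $\det(X_1,X_2,X_3)$ are constant along these trajectories, the latter because $\dv v=0$. This proves the first two assertions, and the bound on $\p_tX$ follows from the equation.

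By the Jacobi identity, $Y=[X_j,B]-c_jB$ satisfies
\[
\p_tY+[v,Y]=\e\big([X_j,\Delta B]-c_j\Delta B\big),\qquad Y(0)=0 .
\]
The right side is bounded by $C\e MKe^{CMt}$, and Gronwall's inequality completes the proof.
\end{proof}

We come to the main linear estimate. Let $v$ and $B$ be smooth fields with $\dv B=0$, and define
\[
\Lambda F=\curl(\curl F\times B)=B\cdot\nabla\curl F-(\curl F)\cdot\nabla B .
\]
For every $F\in H^2$, divergence free or not, one has
\begin{equation}\label{skew}
\int F\cdot\Lambda F\,dx=\int\curl F\cdot(\curl F\times B)\,dx=0 .
\end{equation}
For $|\mu|=s$, let $\mu^k$ denote $\mu$ with its $k$-th entry removed. The terms of orders $s+2$ and $s+1$ that we must control in the differentiated equation are collected in
\begin{equation}\label{Lmu}
\mathcal L_\mu F=\Lambda\p_\mu F+\sum_{k=1}^s(\p_{\mu_k}B\cdot\nabla)\curl\p_{\mu^k}F .
\end{equation}

Suppose that $X_1(t),X_2(t),X_3(t)$ is a $K$-frame for each $t$, that $|c_j|\le K$, and that
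\begin{equation}\label{coef}
|v|_2+|B|_1+\om^{-1}|\p_tX_j|\le M .
\end{equation}
Introduce the space-time vector fields $Z_0=(1,v)$ and $Z_j=(0,X_j)$. Put $c_0=0$ and
\begin{equation}\label{eta}
Y_0=\p_tB+[v,B],\qquad Y_j=[X_j,B]-c_jB,\qquad\eta=\max_{0\le a\le3}\|Y_a/\om\|_{L^\infty}.
\end{equation}
For $I=(a_1,\dots,a_s)\in\{0,1,2,3\}^s$ define
\[
Z^If=A^\mu\p_\mu f,\qquad A^\mu=Z_{a_1}^{\mu_1}\cdots Z_{a_s}^{\mu_s}.
\]
We stress that the coefficients are not differentiated in this definition. By \eqref{Kframe} and \eqref{coef},
\begin{equation}\label{A}
|A^\mu|+|\p_tA^\mu|+\om|\nabla A^\mu|+\om^2|\nabla^2A^\mu|\lesssim w_\mu,\qquad\nabla A^{(0,\dots,0)}=0 .
\end{equation}
The $4\times4$ matrix $(Z_a^\mu/w_\mu)$ is block triangular, with diagonal blocks $1$ and $(X_j/\om)$. Hence it and its inverse are bounded. Taking tensor powers, we obtain
\begin{equation}\label{equiv}
\sum_{|I|=s}|Z^If|^2\simeq\sum_{|\mu|=s}w_\mu^2|\p_\mu f|^2,
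\end{equation}
with constants that depend only on $s$, $K$ and $\|v\|_{L^\infty}$.

\begin{lemma}\label{cancel}
For $|I|=s$ and every smooth field $F$,
\[
\big|\Lambda Z^IF-A^\mu\mathcal L_\mu F\big|\le C(s,K,M)\big(|F|_s+P_s(F)+\eta\,G_s(F)\big),
\]
where
\[
P_s(F)=\sum_{|\mu'|=s-1}w_{\mu'}\,\big|(B\cdot\nabla)\nabla\p_{\mu'}F\big| .
\]
\end{lemma}

\begin{proof}
For a scalar $A$ and a field $H$,
\begin{align*}
\Lambda(AH)={}&A\,\Lambda H+(B\cdot\nabla A)\curl H+\nabla A\times(B\cdot\nabla H)\\
&+(B\cdot\nabla\nabla A)\times H-(\nabla A\times H)\cdot\nabla B .
\end{align*}
Take $A=A^\mu$ and $H=\p_\mu F$. The last two terms are $O(|F|_s)$ by \eqref{A}. The third term vanishes unless $\mu$ has a spatial entry $i$. In that case $\p_\mu=\p_i\p_{\mu'}$ and $|\nabla A^\mu|\lesssim w_{\mu'}$, so the term is $O(P_s(F))$. It remains to estimate
\begin{equation}\label{crit}
(B\cdot\nabla A^\mu)\curl\p_\mu F-\sum_{k=1}^sA^\mu(\p_{\mu_k}B\cdot\nabla)\curl\p_{\mu^k}F .
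\end{equation}
Let $A_k^{\mu'}$, $|\mu'|=s-1$, be the product defining $A^\mu$ with the $k$-th factor removed. The time components of the $Z_a$ are constant. So, by the product rule, \eqref{crit} equals
\[
\sum_{k=1}^sA_k^{\mu'}\,\big(B\cdot\nabla Z_{a_k}^i-Z_{a_k}^\sigma\p_\sigma B^i\big)\,\p_i\curl\p_{\mu'}F,
\]
where $i$ runs over $1,2,3$ and $\sigma$ over $0,1,2,3$. By \eqref{eta} this is
\[
-\sum_{k=1}^sA_k^{\mu'}\,\big((c_{a_k}B+Y_{a_k})\cdot\nabla\big)\curl\p_{\mu'}F .
\]
The terms with $c_{a_k}$ are $O(P_s(F))$. Those with $Y_{a_k}$ are bounded by $C\eta\,\om w_{\mu'}|\nabla^2\p_{\mu'}F|\lesssim\eta\,G_s(F)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We shall obtain the solution as a limit of resistive solutions. We use the following form of the local theory of Chae, Degond and Liu \cite{CDL}. For $\e>0$, $\nu\ge0$ and divergence free data in $H^\infty(\R^3)$, the IVP \eqref{hall} has a unique maximal solution $U\in C^\infty([0,T^*):H^\infty)$, and its $H^3$-norm is unbounded if $T^*<\infty$. The last assertion reflects the energy inequality
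\begin{equation}\label{cdl}
\frac d{dt}\|U\|_{H^k}^2\le C(k,\e)\big(1+\|U\|_{H^3}^2\big)\|U\|_{H^k}^2,\qquad k\ge3 .
\end{equation}

The pressure is $p=(-\Delta)^{-1}\p_i\p_j(u_iu_j-B_iB_j)$. By \eqref{press} and the algebra property, the equations bound each time derivative at the cost of two space derivatives. Thus, uniformly for $0\le\e\le1$,
\begin{equation}\label{data}
\tres U(0)\tres_s\le C\big(s,\nu,\|U_0\|_{H^{2s+4}_\om}\big).
\end{equation}

We begin with the a priori estimate, which holds for every weight in \eqref{weights}.

\begin{proposition}\label{energy}
Let $0<\e\le1$ and $s\ge8$, and let $U\in C^\infty([0,T]:H^\infty_\om)$ solve \eqref{hall}. Let $v=u-\curl B$, let $X_j(t)$ be a $K$-frame for each $t$, and let $|c_j|\le K$. Assume that $\tres U\tres_{s-1}+\om^{-1}|\p_tX_j|\le M$. Then
\[
E_s=\tres U\tres_{s-1}^2+\sum_{|I|=s}\big(\|Z^Iu\|^2+\|Z^IB\|^2\big)
\]
is comparable to $\tres U\tres_s^2$, with constants depending only on $s$, $K$ and $\|v\|_{L^\infty}$. With $\eta$ as in \eqref{eta},
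\begin{equation}\label{Es}
\frac d{dt}E_s\le C(s,\nu,K,M)\Big(1+\frac{\eta^2}\e\Big)E_s .
\end{equation}
\end{proposition}

\begin{proof}
The first claim is \eqref{equiv}. From now on constants may depend on $s,\nu,K,M$, but not on $\e$. By \eqref{sob}, $|U|_5\lesssim M$, so \eqref{coef} holds with a multiple of $M$. Since $\tres\p_tU\tres_{s-1}\le\tres U\tres_s$, the first term of $E_s$ satisfies \eqref{Es}.

\emph{The derivative along $B$.} We claim that
\begin{equation}\label{Ps}
\|P_s(B)\|\lesssim\tres U\tres_s+\e\|G_s(B)\| .
\end{equation}
Let $|\mu'|=s-1$ and apply $\p_{\mu'}$ to the second form of \eqref{frozen}. This gives
\[
B\cdot\nabla\curl\p_{\mu'}B=-\p_t\p_{\mu'}B+\e\Delta\p_{\mu'}B+\mathcal R .
\]
Each term of $\mathcal R$ is a product of two derivatives of $U$, whose orders are at most $s$ and add up to at most $s+1$. Hence $\|w_{\mu'}\mathcal R\|\lesssim\tres U\tres_s$ by \eqref{prod}.

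Now let $F=B\cdot\nabla\p_{\mu'}B$. Since $\dv B=0$, the quantities
\[
\dv F,\qquad\curl F-B\cdot\nabla\curl\p_{\mu'}B,\qquad\nabla F-(B\cdot\nabla)\nabla\p_{\mu'}B
\]
are all $O(|\nabla B|\,|\nabla\p_{\mu'}B|)$. Moreover $\|w_{\mu'}F\|\lesssim\tres U\tres_s$. So \eqref{Ps} follows from \eqref{divcurl}, applied to $F$ with the weight $w_{\mu'}$.

\emph{The differentiated system.} For $|\mu|=s$ we have
\begin{equation}\label{diff}
\begin{aligned}
(\p_t+u\cdot\nabla-\nu\Delta)\p_\mu u-B\cdot\nabla\p_\mu B+\nabla\p_\mu p&=\mathcal R^1_\mu,\\
(\p_t+v\cdot\nabla-\e\Delta)\p_\mu B-B\cdot\nabla\p_\mu u+\mathcal L_\mu B&=\mathcal R^2_\mu .
\end{aligned}
\end{equation}
Indeed, $\mathcal L_\mu B$ consists of the terms of $\p_\mu(B\cdot\nabla\curl B)$ in which at most one derivative falls on the first factor, together with the term $-(\curl\p_\mu B)\cdot\nabla B$ of $\p_\mu(v\cdot\nabla B)$. Every term left in $\mathcal R^1_\mu$ or $\mathcal R^2_\mu$ is a product of two derivatives of $U$, whose orders are at most $s$ and add up to at most $s+2$. Together, the two factors carry at least as many space derivatives as $\p_\mu$ does. Therefore \eqref{prod} and \eqref{press} yield
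\begin{equation}\label{rem}
\|w_\mu\mathcal R^1_\mu\|+\|w_\mu\mathcal R^2_\mu\|+\tres p\tres_s\lesssim\tres U\tres_s .
\end{equation}

Fix $I$ with $|I|=s$, and put $V=Z^Iu$ and $W=Z^IB$. Multiply \eqref{diff} by $A^\mu$ and sum over $\mu$. By \eqref{A}, moving $A^\mu$ across $\p_t$, $u\cdot\nabla$, $v\cdot\nabla$, $B\cdot\nabla$ or $\nabla$ produces an error $O(|U|_s+|p|_s)$. Moving it across $\Delta$ produces an error $O(G_s(f)+|f|_s)$, with $f=u$ or $f=B$. For $\mathcal L_\mu$ we use Lemma \ref{cancel} and \eqref{Ps}. The result is
\begin{equation}\label{VW}
\begin{aligned}
(\p_t+u\cdot\nabla-\nu\Delta)V-B\cdot\nabla W+\nabla Z^Ip&=f_1,\\
(\p_t+v\cdot\nabla+\Lambda-\e\Delta)W-B\cdot\nabla V&=f_2,
\end{aligned}
\end{equation}
where
\[
\|f_1\|\lesssim\tres U\tres_s+\nu\|G_s(u)\|,\qquad
\|f_2\|\lesssim\tres U\tres_s+(\e+\eta)\|G_s(B)\| .
\]

\emph{The energy inequality.} Take the scalar product of \eqref{VW} with $(V,W)$ and integrate. The transport terms vanish because $u$ and $v$ are divergence free. The two terms with $B\cdot\nabla$ cancel each other, and the term with $\Lambda$ vanishes by \eqref{skew}. As $\dv V=\nabla A^\mu\cdot\p_\mu u$, \eqref{A} and \eqref{rem} give
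\[
\Big|\int V\cdot\nabla Z^Ip\,dx\Big|\le\|\dv V\|\,\|Z^Ip\|\lesssim\tres U\tres_s^2 .
\]
Also, \eqref{equiv} applied to $\nabla f$, together with \eqref{A}, shows that
\[
G_s(f)^2\lesssim\sum_{|I|=s}|\nabla Z^If|^2+|f|_s^2 .
\]
Summing over $I$ we find, for some $c>0$,
\begin{align*}
\frac d{dt}E_s&+c\,\nu\|G_s(u)\|^2+c\,\e\|G_s(B)\|^2\\
&\lesssim E_s+E_s^{1/2}\big(\nu\|G_s(u)\|+(\e+\eta)\|G_s(B)\|\big).
\end{align*}
Young's inequality gives \eqref{Es}.
\end{proof}

\begin{proposition}\label{exist}
Let $\om=\ji x\jd^\theta$ with $0\le\theta\le1$. Let $u_0,B_0\in H^\infty_\om$ be divergence free, and suppose that $B_0$ has an adapted $K$-frame. There is $T>0$, depending only on $\nu$, $K$ and a bound for $\|U_0\|_{H^{20}_\om}$, with the following properties.

For each $\e\in[0,1]$ the IVP \eqref{hall} has a solution $U^\e\in C^\infty([0,T]:H^\infty_\om)$, unique in $C([0,T]:H^3)$, and
\begin{equation}\label{unif}
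\sup_{[0,T]}\tres U^\e\tres_s\le C\big(s,\nu,K,\|U_0\|_{H^{2s+4}_\om}\big),\qquad s\ge8 .
\end{equation}
As $\e\to0$, $U^\e\to U^0$ in every $C([0,T]:H^k_\om)$, with an error $O(\e)$ for $k=0$.
\end{proposition}

\begin{proof}
By \eqref{data} we can fix $A_0\ge1$, independent of $\e$, with $\tres U^\e(0)\tres_8\le A_0$.

\emph{Step 1: the weights persist for fixed $\e>0$.} Let $U$ be the maximal $H^\infty$ solution. Apply Proposition \ref{energy} with the bounded weight $\om_n$ and with $X_j=\om_ne_j$, $c_j=0$. This is a frame with an absolute constant. It is not adapted, but \eqref{sob} gives $\eta\lesssim\tres U\tres_7$. The initial norms with weight $\om_n$ are bounded by those with weight $\om$.

Suppose that $\tres U\tres_8\le M$ on $[0,t_1]$, where $Mt_1\le1$. Then $\|\p_tv\|_{L^\infty}\lesssim M$, and so $\|v\|_{L^\infty}\lesssim A_0$ on this interval. Hence
\[
C_1^{-1}\tres U\tres_8^2\le E_8\le C_1\tres U\tres_8^2,
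\]
with $C_1\ge1$ independent of $M$. By \eqref{Es},
\begin{equation}\label{boot}
\tres U(t)\tres_8^2\le C_1^2A_0^2\,e^{C_2t},\qquad0\le t\le t_1,
\end{equation}
where $C_2=C_2(\nu,M,\e)$. Choose $M=2C_1A_0$, and then $\tau\le1/M$ with $e^{C_2\tau}\le2$. A continuity argument gives $\tres U\tres_8\le M$ on $[0,\tau]\cap[0,T^*)$. In particular $T^*>\tau$.

For $s>8$, the constant in \eqref{Es} involves only $\tres U\tres_{s-1}$. By induction, all the norms $\tres U\tres_s$ are bounded on $[0,\tau]$, uniformly in $n$. Letting $n\to\infty$ we obtain $U\in C^\infty([0,\tau]:H^\infty_\om)$, where $\tau$ depends only on $\e$, $\nu$ and $A_0$.

\emph{Step 2: bounds independent of $\e$.} Now use the weight $\om$ and the adapted frame, transported as in Lemma \ref{transport}. Suppose again that $\tres U\tres_8\le M$ on $[0,t_1]$, with $M\ge1$ and $Mt_1\le1$. By \eqref{sob}, the hypothesis of that lemma holds with a multiple of $M$. So the $X_j(t)$ form a $CK$-frame with $C$ absolute, $|\p_tX_j|\lesssim KM$, and $|Y_j|\lesssim\e K$. By \eqref{frozen}, $Y_0=\e\Delta B$. Thus
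\[
\eta\le C(K,M)\,\e ,
\]
and $\eta^2/\e$ is bounded independently of $\e$. We obtain \eqref{boot} with $C_1=C_1(K,A_0)$ and $C_2=C_2(\nu,K,M)$.

Choose $M=2C_1A_0$ and $T\le1/M$ with $e^{C_2T}\le2$. Then $\tres U\tres_8\le M$ for $t\le T$, as long as the solution stays in $H^\infty_\om$. Step 1 can therefore be repeated with a fixed time step until $T$ is reached. Induction on $s$ in \eqref{Es}, together with \eqref{data}, gives \eqref{unif} for $\e>0$.

\emph{Step 3: differences.} Let $U\in C([0,T]:H^3)$ and $U'\in C([0,T]:H^4)$ be solutions with resistivities $\e,\e'\in[0,1]$. Put $(a,b)=U-U'$ and $J'=\curl B'$, and let $\Lambda$ be defined with the field $B$. Then
\begin{align*}
(\p_t+u\cdot\nabla-\nu\Delta)a-B\cdot\nabla b+\nabla(p-p')&=b\cdot\nabla B'-a\cdot\nabla u',\\
(\p_t+(u-J')\cdot\nabla+\Lambda-\e\Delta)b-B\cdot\nabla a&=b\cdot\nabla(u'-J')-a\cdot\nabla B'\\
&\quad+(\e-\e')\Delta B' .
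\end{align*}
Take the scalar product with $(a,b)$. By \eqref{skew} and Gronwall's inequality,
\begin{equation}\label{L2}
\sup_{[0,T]}\|U-U'\|\le C\big(\|U(0)-U'(0)\|+|\e-\e'|\big),
\end{equation}
where $C$ depends only on $T$ and $\sup_{[0,T]}\|U'\|_{H^4}$.

By \eqref{L2}, \eqref{unif} and \eqref{interp}, the family $U^\e$ is Cauchy as $\e\to0$ in every $C([0,T]:H^k_\om)$. Its limit $U^0$ solves \eqref{hall} with $\e=0$. The equations show that the time derivatives converge as well. So $U^0$ is smooth in time and satisfies \eqref{unif}. The rate of convergence and the uniqueness follow from \eqref{L2}.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Let $\om=\ji x\jd^{m/2}$. Lemma \ref{frame} shows that the hypotheses define an open subset of $\mathcal X$, and that $K$ is locally uniform on it. Proposition \ref{exist} then gives existence with a locally uniform $T$, uniqueness, and assertion (ii).

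Next we check that the solution remains in the class. For $\e=0$ we have $\p_tB=-[v,B]$. This is a quadratic expression in $U$ in which every term contains one or two space derivatives. By \eqref{sob}, for $|\alpha|\le3$,
\[
\om^{|\alpha|}|\p^\alpha\p_tB|\lesssim\om^{-1}\om^{-3}\|U\|_{H^7_\om}^2=\ji x\jd^{-2m}\|U\|_{H^7_\om}^2 .
\]
Since $2m>2$, it follows that
\begin{equation}\label{Nt}
N(B(t)-B(t'))\le C|t-t'| .
\end{equation}
Hence $U\in C([0,T]:\mathcal X)$. Moreover $\ji x\jd^m|B(t,x)|\ge\lambda-Ct$, which is at least $\lambda/2$ after $T$ is decreased.

Let $\Phi_t$ be the flow of $v$. By \eqref{frozen}, $B(t,\Phi_t(x))=D\Phi_t(x)B_0(x)$, so $\Phi_t$ maps the field lines of $B_0$ onto those of $B(t)$. Since $|\Phi_t(x)-x|\le t\sup|v|$, condition \eqref{h3} is preserved.

Finally, let $U_0^{(l)}\to U_0$ in $\mathcal X$, within a neighborhood on which $K$ and $T$ are uniform. The solutions $U^{(l)}$ are bounded in every $H^k_\om$ by \eqref{unif}, and they converge to $U$ in $C([0,T]:L^2)$ by \eqref{L2}. By \eqref{interp} they converge in every $C([0,T]:H^k_\om)$. The bilinear form of the estimate that led to \eqref{Nt} gives
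\[
\sup_{[0,T]}N(B^{(l)}-B)\le N(B_0^{(l)}-B_0)+CT\sup_{[0,T]}\|U^{(l)}-U\|_{H^7_\om}\longrightarrow0 .
\]
This proves (i) and completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Theorem \ref{thm2}]
Delete $u$, $p$ and the equation for $u$ throughout, so that $v=-\curl B$. The construction of resistive solutions in \cite{CDL}, by mollification and the inequality \eqref{cdl}, applies to the remaining equation without change. In the arguments above, the equation for $u$ served only to estimate $u$ and to cancel the terms $B\cdot\nabla V$ in \eqref{VW} and $B\cdot\nabla a$ in Step 3. These terms are now absent, and all the other steps are the same.
\end{proof}

\end{document}
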